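\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Chern slopes of negatively curved K\"ahler surfaces]{Chern slopes of compact K\"ahler surfaces of negative holomorphic (bi)sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

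\begin{abstract}
We show that every rational number in $(2/7,3]$ is the Chern slope $c_1^2/c_2$ of a compact K\"ahler surface of negative holomorphic sectional curvature, and that these slopes have no accumulation point outside $[2/7,3]$. If the fundamental group is prescribed to be any projective group, the slopes are still dense in $[1/2,3]$. For negative holomorphic bisectional curvature their closure is exactly $[1,3]$. In particular, there are simply connected surfaces of negative bisectional curvature with slope arbitrarily close to that of a ball quotient. As an application, we prove two conjectures of Troncoso and Urz\'ua. The analytic tool is an extension of Wan's construction of negatively curved K\"ahler metrics from smooth fibrations to arbitrary holomorphic maps.
\end{abstract}

\maketitle

\section{Introduction}

A compact K\"ahler surface $S$ of negative holomorphic sectional curvature is hyperbolic and has ample canonical bundle. It therefore has a place in the geography of surfaces of general type, measured by its \emph{Chern slope}
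\[
s(S)=c_1^2(S)/c_2(S).
\]
The slope is at most $3$, with equality exactly for ball quotients. This paper studies how negative curvature restricts the slope.

The classical examples have slope between $2$ and $3$. Among them are products of curves, ball quotients and Kodaira fibrations. Negatively curved K\"ahler metrics on Kodaira fibrations were found by Cheung \cite{Che}, To and Yeung \cite{TY}, and Wan \cite{Wan}. Mohsen \cite{Moh} constructed negatively curved complete intersections. In projective space these are simply connected and have slope less than $2$.

According to Broder and Gaussier \cite{BG}, every surface known before their work to have negative holomorphic sectional curvature had slope in $(8/5,3]$. They realized every rational slope in $(2/7,2/3)$, by metrics that are Hermitian but not K\"ahler. Their work leaves the following problem.

\begin{problem}\label{problem}
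Which numbers are Chern slopes of compact K\"ahler surfaces of negative holomorphic sectional curvature?
\end{problem}

Our first result answers it up to a discrete set.

\begin{theorem}\label{thm:all}
Every rational number in $(2/7,3]$ is the Chern slope of a compact K\"ahler surface of negative holomorphic sectional curvature. For each $\epsilon>0$, only finitely many slopes of such surfaces are smaller than $2/7-\epsilon$. Hence the set of accumulation points of these slopes is exactly $[2/7,3]$.
\end{theorem}

Geography is harder when the fundamental group is fixed. Roulleau and Urz\'ua \cite{RU} proved that the slopes of simply connected surfaces of general type are dense in $[2,3]$. Call a group \emph{projective} if it is the fundamental group of a smooth projective variety. Troncoso and Urz\'ua \cite{TU} proved that the slopes of minimal surfaces of general type with any given projective fundamental group are dense in $[1,3]$. They ended their paper with two conjectures, which we state together.

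\begin{conjecture}[\cite{TU}]\label{conj}
Let $G$ be a projective group. The slopes of smooth projective surfaces $S$ with $\pi_1(S)\cong G$ are dense in $[1,3]$ when $K_S$ is required to be ample, and also when $S$ is required to be Brody hyperbolic.
\end{conjecture}

We prove a stronger statement, in terms of curvature.

\begin{theorem}\label{thm:group}
Let $G$ be a projective group, and consider smooth projective surfaces $S$ with $\pi_1(S)\cong G$.
\begin{enumerate}
\item[(i)] The slopes of those admitting a K\"ahler metric of negative holomorphic sectional curvature are dense in $[1/2,3]$.
\item[(ii)] The slopes of those admitting a K\"ahler metric of negative holomorphic bisectional curvature have closure exactly $[1,3]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:TU}
Conjecture \ref{conj} holds, even for surfaces with ample cotangent bundle. In particular, there are simply connected hyperbolic surfaces with ample cotangent bundle and slope arbitrarily close to $3$.
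\end{corollary}

\begin{remark}
The interval in (i) is optimal for $G=\Z^4$. A surface with this group has $q=2$ and no fibration over a curve of genus $2$, so it has maximal Albanese dimension. The Severi inequality $K^2\geq4\chi$, proved by Pardini \cite{Par}, then gives $s\geq1/2$. We do not determine the isolated slopes below $2/7$, nor the slopes below $1/2$ for other individual groups.
\end{remark}

The metrics in Theorems \ref{thm:all} and \ref{thm:group}(i) come from an idea of Wan \cite{Wan}. For a holomorphic submersion, he adds a large multiple of a negatively curved K\"ahler form on the base to a closed form that is negatively curved on the fibers. The maps we need are ramified or have singular fibers, so his horizontal and vertical splitting is not available. We replace it by a condition on $2$-jets, called vertical negativity (Definition \ref{def:vert}).

\begin{theorem}\label{thm:adiabatic}
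Let $f:X\to Y$ be a holomorphic map of compact complex manifolds, and let $\omega_Y$ be a K\"ahler metric of negative holomorphic sectional curvature. Let $\omega$ be a closed real $(1,1)$-form on $X$. Suppose that for every $y\in Y$ there is $\varphi_y\in C^\infty(X,\mathbb R)$ such that $\omega+\ddb\varphi_y$ is vertically negative at every point of $f^{-1}(y)$. Then there is $\varphi\in C^\infty(X,\mathbb R)$ such that
\[
\Omega_k=k\,f^*\omega_Y+\omega+\ddb\varphi
\]
is a K\"ahler metric of negative holomorphic sectional curvature for all large $k$.
\end{theorem}

\begin{remark}
The second ingredient is a sequence of simply connected surfaces with slope tending to $3$, immersed in projective space with degree small compared with their Chern numbers (Theorem \ref{thm:Xp}). It starts from Hirzebruch's arrangement of elliptic curves \cite{Hir}. The idea of passing to a simply connected quotient and adding a few branch curves is due to \cite{RU}. Prescribing the group by a complete intersection in a product goes back to Catanese \cite{Cat} and is the method of \cite{TU}. The new point is that the small line bundle defines an immersion, so that it contracts no curve. Varying the slope by double covers and by base change \cite{Som} is standard.
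\end{remark}

Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:metrics} proves Theorem \ref{thm:adiabatic}. Section \ref{sec:surfaces} constructs the simply connected surfaces. Section \ref{sec:app} proves Theorem \ref{thm:group}, Corollary \ref{cor:TU} and Theorem \ref{thm:all}.

\section{Holomorphic (bi)sectional curvature and Chern slopes}\label{sec:prelim}

The curvature tensor of a K\"ahler metric $\omega=\sqrt{-1}\,g_{i\bar j}\,dz^i\wedge d\bar z^j$ is
\[
R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}g_{i\bar j}+g^{a\bar b}\,\partial_kg_{i\bar b}\,\partial_{\bar l}g_{a\bar j}.
\]

\begin{definition}
The metric has negative holomorphic sectional curvature if $R(\xi,\bar\xi,\xi,\bar\xi)<0$ for all $\xi\neq0$. It has negative holomorphic bisectional curvature if $R(\xi,\bar\xi,\xi',\bar\xi')<0$ for all $\xi,\xi'\neq0$.
\end{definition}

By the Gauss equation, both conditions survive pullback by holomorphic immersions. A compact K\"ahler manifold of negative holomorphic sectional curvature is Brody hyperbolic by the Ahlfors--Schwarz lemma. It is projective with ample canonical bundle by \cite{WY,ToY}. For a surface, the Bogomolov--Miyaoka--Yau inequality then gives $0<s\leq3$. Negative bisectional curvature makes the cotangent bundle ample, and then $c_1^2>c_2$ by \cite{FL}.

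For a real $(1,1)$-form $\eta=\sqrt{-1}\,\eta_{i\bar j}\,dz^i\wedge d\bar z^j$ and a holomorphic germ $\gamma$ defined near $0\in\C$, put
\[
Q_\eta(\gamma)=\frac{\partial^2}{\partial t\,\partial\bar t}\Big|_{t=0}\Bigl(\eta_{i\bar j}(\gamma)\,\dot\gamma^i\,\overline{\dot\gamma^j}\Bigr).
\]
This number is linear in $\eta$ and depends only on the $2$-jet of $\gamma$. Moreover,
\[
Q_{f^*\eta}(\gamma)=Q_\eta(f\circ\gamma),\qquad
Q_{\ddb\varphi}(\gamma)=\partial_t^2\partial_{\bar t}^2(\varphi\circ\gamma)(0).
\]
If $\omega$ is K\"ahler and $\xi=\dot\gamma(0)$, normal coordinates give
\begin{equation}\label{eq:Q}
Q_\omega(\gamma)=|\nabla_t\dot\gamma(0)|^2-R(\xi,\bar\xi,\xi,\bar\xi).
\end{equation}
This linear description of curvature underlies the classical theorem on sums of negatively curved metrics \cite{Wu}. Since $\nabla_t\dot\gamma(0)$ can be prescribed freely, \eqref{eq:Q} yields the following lemma.

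\begin{lemma}\label{lem:Q}
Let $\omega$ be a K\"ahler metric.
\begin{enumerate}
\item[(a)] Its holomorphic sectional curvature is negative if and only if $Q_\omega(\gamma)>0$ whenever $\dot\gamma(0)\neq0$. In that case $Q_\omega(\gamma)\geq0$ for all $\gamma$, with equality exactly when $\dot\gamma(0)=\ddot\gamma(0)=0$.
\item[(b)] Let $\mathcal N(\omega)$ be the set of $2$-jets with $|\dot\gamma(0)|_\omega=1$ and $Q_\omega(\gamma)\leq0$. The map $\gamma\mapsto\gamma(0)$ is proper on $\mathcal N(\omega)$.
\end{enumerate}
\end{lemma}

We use the Lefschetz theorem in this form: a smooth ample divisor in a projective manifold of dimension at least $3$ is connected and has the same fundamental group as the manifold. We also use the next two results.

\begin{theorem}[Mohsen \cite{Moh}]\label{thm:Mohsen}
Let $M$ be a projective manifold with a K\"ahler metric and an ample line bundle, and let $\dim M\geq4d-1$. Then $M$ contains smooth $d$-dimensional complete intersections of ample divisors on which the induced metric has negative holomorphic bisectional curvature.
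\end{theorem}

\begin{lemma}[Nori {\cite[Lemma 1.5]{Nor}}]\label{lem:Nori}
Let $U\to\PP^1$ be a surjective morphism from a smooth connected complex algebraic variety. Suppose that the general fiber $F$ is connected and that every fiber contains a point where the morphism is smooth. Then $\pi_1(F)\to\pi_1(U)$ is surjective.
\end{lemma}

\section{Curvature of K\"ahler metrics along a holomorphic map}\label{sec:metrics}

In this section $f:X\to Y$ and $\omega_Y$ are as in Theorem \ref{thm:adiabatic}.

\subsection{Definition of the K\"ahler metrics}

\begin{definition}\label{def:vert}
A germ $\gamma$ in $X$ with $\dot\gamma(0)\neq0$ is \emph{vertical} if the first two derivatives of $f\circ\gamma$ vanish at $0$. A closed real $(1,1)$-form $\eta$ is \emph{vertically negative} at $x$ if it is positive definite on $\ker df_x$ and $Q_\eta(\gamma)>0$ for every vertical germ with $\gamma(0)=x$.
\end{definition}

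A K\"ahler metric of negative holomorphic sectional curvature near $x$ is vertically negative at $x$. If $f$ is a submersion at $x$, the vertical $2$-jets are the $2$-jets of regular curves in the fiber. The condition then says that $\eta$ restricts on the fiber to a metric of negative holomorphic sectional curvature at $x$, which is the hypothesis of \cite{Wan}.

\begin{lemma}\label{lem:open}
The set of points at which $\eta$ is vertically negative is open.
\end{lemma}

\begin{proof}
Let $x$ be such a point. Since $\eta$ is positive on $\ker df_x$, the form $\Omega=kf^*\omega_Y+\eta$ is K\"ahler near $x$ for some $k$. It agrees with $\eta$ on $\ker df$, and $Q_\Omega=Q_\eta$ on vertical germs. The vertical jets form a closed subset of $\mathcal N(\Omega)$. By Lemma \ref{lem:Q}(b), their base points form a closed set, and this set does not contain $x$.
\end{proof}

\begin{proposition}\label{prop:patch}
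Under the hypothesis of Theorem \ref{thm:adiabatic}, there is $\varphi$ such that $\eta=\omega+\ddb\varphi$ is vertically negative at every point of $X$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:open} and the properness of $f$, there are a finite open cover $(U_i)$ of $Y$ and functions $\varphi_i$ such that $\eta_i=\omega+\ddb\varphi_i$ is vertically negative on $f^{-1}(U_i)$. Take a partition of unity $(\chi_i)$ subordinate to $(U_i)$, and put
\[
\varphi=\sum_i(\chi_i\circ f)\,\varphi_i.
\]
Let $\gamma$ be a germ with $\gamma(0)=x$, and suppose that $f\circ\gamma$ is constant modulo $t^m$. Then
\[
\chi_i(f(\gamma(t)))=\chi_i(f(x))+t^ma_i(t)+\bar t^{\,m}\,\overline{a_i(t)}
\]
with $a_i$ smooth. The operator $\partial_t^{m-1}\partial_{\bar t}^{m-1}|_{t=0}$ kills all smooth multiples of $t^m$ and of $\bar t^{\,m}$. Taking $m=2$ and then $m=3$, we obtain
\[
\eta=\sum_i\chi_i(f(x))\,\eta_i\ \text{ on }\ker df_x,\qquad
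Q_\eta(\gamma)=\sum_i\chi_i(f(x))\,Q_{\eta_i}(\gamma)\ \text{ for vertical }\gamma.
\]
Both expressions are convex combinations of positive terms.
\end{proof}

\subsection{Negativity of holomorphic sectional curvature}

\begin{proof}[Proof of Theorem \ref{thm:adiabatic}]
Take $\eta$ from Proposition \ref{prop:patch} and put $\Omega_k=kf^*\omega_Y+\eta$. The unit vectors on which $\eta\leq0$ form a compact set disjoint from $\ker df$. Hence $\Omega_{k_0}$ is K\"ahler for some $k_0$. For $k\geq k_0$,
\begin{equation}\label{eq:sum}
Q_{\Omega_k}(\gamma)=Q_{\Omega_{k_0}}(\gamma)+(k-k_0)\,Q_{\omega_Y}(f\circ\gamma).
\end{equation}
By Lemma \ref{lem:Q}(a), the last factor is nonnegative, and it is positive unless $\gamma$ is vertical.

Normalize $|\dot\gamma(0)|_{\Omega_{k_0}}=1$. Outside $\mathcal N(\Omega_{k_0})$ the first term of \eqref{eq:sum} is positive, so the sum is positive. The set $\mathcal N(\Omega_{k_0})$ is compact. It contains no vertical jet, because $Q_{\Omega_{k_0}}=Q_\eta>0$ on vertical jets. On this set we therefore have $Q_{\omega_Y}(f\circ\gamma)\geq c>0$ and $Q_{\Omega_{k_0}}\geq-C$. So \eqref{eq:sum} is positive everywhere once $k>k_0+C/c$, and Lemma \ref{lem:Q}(a) concludes the proof.
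\end{proof}

\subsection{Finite maps and nodal fibers}

\begin{corollary}\label{cor:finite}
If $f$ has finite fibers, then $X$ has a K\"ahler metric of negative holomorphic sectional curvature.
\end{corollary}

\begin{proof}
Take $\omega=0$. Choose $\varphi_y$ equal to $-\log(1-|z|^2)$ in local coordinates centered at each point of $f^{-1}(y)$, and apply Theorem \ref{thm:adiabatic}.
\end{proof}

Next fix a curve $C$ of genus $2$. For each $m\geq3$, Broder and Gaussier \cite[Theorem 3.1 and the two lemmas after it]{BG} construct a smooth double cover $T_m\to\PP^1\times C$ with
\begin{equation}\label{eq:Tm}
s(T_m)=\frac{2(m+2)}{7m+2}.
\end{equation}
The projection $f:T_m\to C$ has smooth fibers of genus $3$. Each singular fiber has exactly one node, and its normalization has genus $2$. Near a node the cover is $z^2=t-x^2$ with $f=t$. Thus the covering involution $\iota$ exchanges the two branches.

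\begin{corollary}\label{cor:nodal}
Each $T_m$ has a K\"ahler metric of negative holomorphic sectional curvature.
\end{corollary}

\begin{proof}
Give $C$ its hyperbolic metric, and let $\omega$ be an $\iota$-invariant K\"ahler form on $T_m$. Let $\nu:\widetilde F\to F$ be the normalization of a fiber. There is an $\iota$-invariant function $u$ on $\widetilde F$ such that $\nu^*\omega+\ddb u$ is a positive multiple of the hyperbolic metric. If $F$ is smooth, any smooth extension of $u$ serves as $\varphi_y$.

Suppose that $F$ has a node. By invariance, $u$ has the same value at its two preimages. Choose coordinates $(z_1,z_2)$ near the node with $f=z_1z_2$, and a local potential $\psi$ of $\omega$. Let $\Phi_i(z_i)$ be the function $\psi+u$ on the $z_i$-axis. Then $\Phi_1(0)=\Phi_2(0)$, so
\[
\Phi_1(z_1)+\Phi_2(z_2)-\Phi_1(0)-\psi(z_1,z_2)
\]
is a smooth local extension of $u$. By a partition of unity, there is a global extension $\varphi_y$ of $u$ that agrees with it near the node.

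Near the node, $\omega+\ddb\varphi_y$ is a product of two hyperbolic metrics, which has negative holomorphic sectional curvature. At the other points of $F$, the map $f$ is a submersion and the form restricts to a hyperbolic metric on $F$. So the form is vertically negative along $F$, and Theorem \ref{thm:adiabatic} applies.
\end{proof}

\section{Simply connected surfaces with a small polarization}\label{sec:surfaces}

\begin{theorem}\label{thm:Xp}
For every odd prime $p$ there are a simply connected smooth projective surface $X=X_p$ and a globally generated line bundle $\Gamma$ on $X$ with the following properties. The morphism defined by $|\Gamma|$ is an immersion, so that $\Gamma$ is ample. As $p\to\infty$,
\[
c_1^2(X)=24p^7+O(p^6),\qquad c_2(X)=8p^7+O(p^6),
\]
\[
K_X\cdot\Gamma=O(p^6),\qquad \Gamma^2=O(p^5).
\]
\end{theorem}

\subsection{Definition of the surfaces}

Let $\zeta=e^{\pi\sqrt{-1}/3}$, $E=\C/\Z[\zeta]$ and $A=E\times E$. Following \cite{Hir}, consider the homomorphisms $A\to E$ given by
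\[
\ell_1=z,\qquad \ell_2=w,\qquad \ell_3=w-z,\qquad \ell_4=w-\zeta z.
\]
Since $\zeta$ and $1-\zeta$ are units, $(\ell_i,\ell_j):A\to E\times E$ is an isomorphism for $i\neq j$.

Let $\Sigma$ be the Kummer surface of $A$, that is, the minimal resolution of $A/\{\pm1\}$. It is a K3 surface, so it is simply connected, $K_\Sigma=0$ and $c_2(\Sigma)=24$. Each $\ell_j$ induces a morphism
\[
\phi_j:\Sigma\to E/\{\pm1\}=\PP^1.
\]
Let $F_j$ be a general fiber of $\phi_j$. Away from the four images of $E[2]$, the fibers are smooth elliptic curves disjoint from the sixteen exceptional curves. Each of the four remaining fibers contains exceptional curves with multiplicity one. For $i\neq j$, a smooth fiber of $\phi_i$ meets a smooth fiber of $\phi_j$ transversally in two points.

Put
\[
\Lambda=\tfrac1{4p}(1,\zeta^2)+A[2p].
\]
This set has $16p^4$ points and is stable under $-1$. The values $\ell_j(1,\zeta^2)$ are $1,\ \zeta-1,\ \zeta-2,\ -1$, and none lies in $2\Z[\zeta]$. Hence $\ell_j(\Lambda)$ is a nontrivial coset of $E[2p]$, and it misses $E[2]$.

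Let $D_j\subset\Sigma$ be the union of the $2p^2$ smooth fibers of $\phi_j$ over $\ell_j(\Lambda)/\{\pm1\}$. For $i\neq j$ we have
\[
\ell_i^{-1}(\ell_i(\Lambda))\cap\ell_j^{-1}(\ell_j(\Lambda))=\Lambda.
\]
So any two of $D_1,\dots,D_4$ meet exactly in the set $P=\Lambda/\{\pm1\}$ of $8p^4$ points.

For $j=2,3,4$, let $D_j'$ be a union of $p$ smooth fibers of $\phi_1$. Choose these $3p$ fibers distinct and not contained in $D_1$. For $i,j\in\{2,3,4\}$, the curves $D_i'$ and $D_j$ meet in $4p^3$ points. These are nodes of
\[
\Delta=D_1+\sum_{j=2}^4(D_j+D_j').
\]
Let $\sigma:Z\to\Sigma$ blow up $P$ and the three sets $P_j=D_j\cap D_j'$. We denote strict transforms by a tilde. Then $\widetilde\Delta$ is a normal crossing divisor with elliptic components. Its $24p^3$ nodes are the points of $\widetilde D_i'\cap\widetilde D_j$ with $i\neq j$ in $\{2,3,4\}$.

For $j=2,3,4$, put $L_j^+=2pF_j$ and $L_j^-=(2p+1)F_1$. Then $D_j\sim pL_j^+$ and $D_1+D_j'\sim pL_j^-$. Choose a rational function $u_j$ on $\Sigma$ with divisor
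\[
D_j-D_1-D_j'-p(L_j^+-L_j^-).
\]
The multiplicities cancel at every point that was blown up, so
\begin{equation}\label{eq:pull}
\sigma^*(D_j-D_1-D_j')=\widetilde D_j-\widetilde D_1-\widetilde D_j'.
\end{equation}

Let $\pi:X\to Z$ be the normalization of $Z$ in the field generated by $t_j=u_j^{1/p}$ for $j=2,3,4$, and put $\rho=\sigma\circ\pi$. The Galois group is $(\Z/p)^3$, with basis $e_2,e_3,e_4$ dual to the $t_j$. By \eqref{eq:pull}, the cover is branched exactly along $\widetilde\Delta$. The monodromies around $\widetilde D_j$, $\widetilde D_j'$ and $\widetilde D_1$ are
\[
e_j,\qquad -e_j,\qquad -e_2-e_3-e_4.
\]
The two monodromies at each node are independent. Hence $X$ is smooth. Locally $\pi$ is $(a,b)\mapsto(a^p,b)$ over a smooth point of $\widetilde\Delta$, and $(a,b)\mapsto(a^p,b^p)$ over a node.

Let $\mathcal E$ be the sum of the $8p^4$ exceptional curves over $P$. Let $\mathcal E'$ be the sum of the $12p^3$ exceptional curves over $P_2\cup P_3\cup P_4$. Then
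\begin{align}
K_X&\equiv\pi^*\Bigl(\mathcal E+\mathcal E'+\bigl(1-\tfrac1p\bigr)\widetilde\Delta\Bigr)\label{eq:KX}\\
&=\pi^*\Bigl(\bigl(1-\tfrac1p\bigr)\sigma^*\Delta-\bigl(3-\tfrac4p\bigr)\mathcal E-\bigl(1-\tfrac2p\bigr)\mathcal E'\Bigr).\nonumber
\end{align}
Since $\Delta^2=96p^4+72p^3$, we obtain
\[
c_1^2(X)=p^3\bigl(96p^4-9\cdot8p^4+O(p^3)\bigr)=24p^7+O(p^6).
\]
Adding Euler characteristics over the strata of $\widetilde\Delta$ gives
\[
c_2(X)=p^3\Bigl(24+8p^4+12p^3+24p^3\bigl(1-\tfrac1p\bigr)^2\Bigr)=8p^7+O(p^6).
\]

\subsection{The fundamental group}

\begin{proposition}\label{prop:pi1}
The surface $X$ is simply connected.
\end{proposition}

\begin{proof}
Put $U=Z\setminus\widetilde\Delta$ and $\Pi=\pi_1(U)$. Consider $\phi=\phi_1\circ\sigma:U\to\PP^1$. Its general fiber is a punctured elliptic curve. Every fiber contains a point where $\phi$ is smooth. Indeed, over the values belonging to $D_1$ or $D_j'$ we can use an exceptional curve of $\sigma$. Over the images of $E[2]$ we can use an exceptional curve of the Kummer surface. By Lemma \ref{lem:Nori}, the fundamental group of a general fiber surjects onto $\Pi$.

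Let $C$ be a component of $D_j'$. It meets $D_2+D_3+D_4$ transversally at smooth points of that divisor. So, over a small punctured disc $\mathbb D^*$ around $\phi_1(C)$, the map $\phi$ is topologically a product $\mathbb D^*\times C^\circ$, where $C^\circ$ is a general fiber. A loop in the first factor is a meridian of $\widetilde C$. It commutes with the image of $\pi_1(C^\circ)$, which is all of $\Pi$. Hence this meridian is central.

An exceptional curve over $P_j$ meets $U$ in a twice punctured sphere. The loops around its punctures are meridians of a component of $\widetilde D_j$ and of a component of $\widetilde D_j'$, so these meridians are mutually inverse. Every component of $D_j$ meets every component of $D_j'$. Consequently all meridians of $\widetilde D_j$ equal one central element $g_j$, and all meridians of $\widetilde D_j'$ equal $g_j^{-1}$.

An exceptional curve over $P$ meets $U$ in a sphere with four punctures. This shows that every meridian of $\widetilde D_1$ equals $(g_2g_3g_4)^{-1}$.

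As $Z$ is simply connected, the meridians normally generate $\Pi$. Thus $\Pi$ is abelian and generated by $g_2,g_3,g_4$. The monodromy sends $g_j$ to $e_j$, so its kernel $\pi_1(\pi^{-1}(U))$ is generated by the elements $g_j^p$. Each of these lifts to a meridian of a ramification curve, and so becomes trivial in $X$. Since $\pi_1(\pi^{-1}(U))\to\pi_1(X)$ is surjective, $\pi_1(X)$ is trivial.
\end{proof}

\subsection{The polarization}

For $j=2,3,4$, define reduced divisors $R_j^\pm$ on $X$ by
\[
\pi^*\widetilde D_j=pR_j^+,\qquad \pi^*(\widetilde D_1+\widetilde D_j')=pR_j^-.
\]
The divisors $R_j^+$ and $R_j^-$ are disjoint. The divisor of $t_j$ is $R_j^+-R_j^--\rho^*(L_j^+-L_j^-)$, so
\begin{equation}\label{eq:Gj}
\Gamma_j:=R_j^++\rho^*L_j^-\ \sim\ R_j^-+\rho^*L_j^+.
\end{equation}
The systems $|L_j^\pm|$ are base point free, and hence so is $|\Gamma_j|$. Fix a very ample divisor $\theta$ on $\Sigma$, independent of $p$, and put
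\[
\Gamma=\rho^*\theta+\Gamma_2+\Gamma_3+\Gamma_4.
\]

\begin{proposition}\label{prop:imm}
The morphism defined by $|\Gamma|$ is an immersion.
\end{proposition}

\begin{proof}
Let $x\in X$, and let $v\in T_xX$ lie in the kernel of its differential. Each of the four summands of $\Gamma$ is globally generated, so $v$ is also killed by the morphism defined by each summand. In particular, $d\rho(v)=0$.

In \eqref{eq:Gj}, replace $L_j^\pm$ by members of $|L_j^\pm|$ that miss $\rho(x)$. The ratio of the two resulting sections of $\Gamma_j$ is a holomorphic map $\tau_j$ from a neighborhood of $x$ to $\PP^1$, and $d\tau_j(v)=0$. Its divisor near $x$ is $R_j^+-R_j^-$. Moreover, $\tau_j^p=h_j\circ\rho$ for a rational function $h_j$ on $\Sigma$ whose divisor near $\rho(x)$ is $D_j-D_1-D_j'$.

We first show that $d\pi(v)=0$. This is clear if $\rho(x)$ was not blown up. Otherwise $d\pi(v)$ is tangent to the exceptional curve over $\rho(x)$. Choose $j$ with $\rho(x)\in P\cup P_j$. On that exceptional curve, $h_j\circ\sigma$ is a ratio of two independent linear forms, so it is an isomorphism onto $\PP^1$. Its differential kills $d\pi(v)$, because $d(\tau_j^p)(v)=0$. Hence $d\pi(v)=0$.

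Now each ramification curve through $x$ has $\tau_j$ or $1/\tau_j$ as a local equation, for some $j$. So $v$ is tangent to all ramification curves through $x$. In the local forms $(a^p,b)$ and $(a^p,b^p)$ of $\pi$, this and $d\pi(v)=0$ force $v=0$. If no ramification curve passes through $x$, then $d\pi$ is injective and again $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Xp}]
Only the two estimates involving $\Gamma$ remain. Put
\[
\Theta=\theta+\sum_{j=2}^4(L_j^++L_j^-).
\]
The divisors $\Theta$ and $\Delta$ are nef. They are combinations of the fixed classes $\theta,F_1,\dots,F_4$, with coefficients $O(p)$ and $O(p^2)$ respectively.

Since $pR_j^+\leq\rho^*D_j\sim p\rho^*L_j^+$, the class $\rho^*\Theta-\Gamma$ is numerically equivalent to an effective $\mathbb Q$-divisor. By the first line of \eqref{eq:KX}, the same holds for $K_X$ and for $\rho^*\Delta-K_X$. Therefore
\[
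0<\Gamma^2\leq\Gamma\cdot\rho^*\Theta\leq p^3\,\Theta^2=O(p^5)
\]
and
\[
0\leq K_X\cdot\Gamma\leq\rho^*\Delta\cdot\Gamma\leq p^3\,\Delta\cdot\Theta=O(p^6).\qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Surfaces with prescribed fundamental group}

Let $M$ be a projective manifold with $\pi_1(M)\cong G$. Apply Theorem \ref{thm:Mohsen} to $M\times\PP^{23}$. We obtain a projective manifold $Y$ of dimension $6$ with a K\"ahler metric of negative bisectional curvature. By the Lefschetz theorem, $Y\to M$ induces an isomorphism of fundamental groups. Fix a very ample line bundle $B$ on $Y$. The pair $(Y,B)$ does not depend on $p$.

With $X=X_p$ and $\Gamma$ as in Theorem \ref{thm:Xp}, the line bundle $H=\Gamma\boxtimes B$ on $X\times Y$ is ample and globally generated. Let $W$ be the intersection of five general members of $|H|$.

\begin{lemma}\label{lem:W}
The variety $W$ is a smooth threefold with $\pi_1(W)\cong G$, and the projection $W\to Y$ is an immersion. Hence $W$ has a K\"ahler metric of negative bisectional curvature.
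\end{lemma}

\begin{proof}
Smoothness follows from Bertini's theorem. The Lefschetz theorem and Proposition \ref{prop:pi1} give $\pi_1(W)\cong\pi_1(X\times Y)\cong G$.

The projection fails to be an immersion at $(x,y)\in W$ exactly when some nonzero $v\in T_xX$ satisfies $ds(v,0)=0$ for each of the five defining sections $s$. Fix $(x,[v],y)$. By Proposition \ref{prop:imm}, the equations $s(x,y)=0$ and $ds(v,0)=0$ are two independent linear conditions on $s\in H^0(H)$. They impose ten conditions on five sections. The triples $(x,[v],y)$ form a variety of dimension $3+6=9$. So a general choice of sections avoids all of them.
\end{proof}

On $W$, put
\[
a=K_W^2\cdot H,\qquad b=c_2(W)\cdot H,\qquad \kappa=K_W\cdot H^2,\qquad \delta=H^3.
\]
Both $\kappa$ and $\delta$ are positive, since $K_W$ and $H$ are ample. We compute these numbers on $X\times Y$, using $[W]=H^5$ and $c(W)=c(X)c(Y)(1+H)^{-5}$. Each nonzero term has degree two on $X$. The number $c_1^2(X)$ occurs only in $a$, and $c_2(X)$ occurs only in $b$, each with coefficient $B^6$. All other terms are multiples of $K_X\cdot\Gamma$ or $\Gamma^2$, with coefficients depending only on $(Y,B)$. Theorem \ref{thm:Xp} therefore gives
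\begin{equation}\label{eq:limits}
a/b\to3,\qquad \kappa/b\to0,\qquad \delta/b\to0\qquad(p\to\infty).
\end{equation}

\begin{lemma}\label{lem:dense}
Let $a,b,\kappa,\delta$ be positive numbers depending on $p$ and satisfying \eqref{eq:limits}. Let $\lambda\in\{1,2\}$, and put
\[
r_p(t)=\frac{a+2\kappa t+\delta t^2}{b+\kappa t+\lambda\delta t^2}.
\]
Then the closure of the set of values $r_p(k)$, over all large $p$ and all integers $k\geq1$, contains $[1/\lambda,3]$.
\end{lemma}

\begin{proof}
We have $r_p(0)\to3$ as $p\to\infty$, and $r_p(t)\to1/\lambda$ as $t\to\infty$. So each number in $(1/\lambda,3)$ is a value of $r_p$ on $(0,\infty)$ when $p$ is large. For large $p$ we also have $0<r_p\leq4$ on $[0,\infty)$, and hence
\[
|r_p'(t)|\leq C\,\frac{\kappa+\delta t}{b+\delta t^2}\leq C\Bigl(\frac\kappa b+\sqrt{\frac\delta b}\,\Bigr).
\]
The right side tends to $0$. Replacing $t$ by the nearest positive integer thus changes $r_p(t)$ by $o(1)$.
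\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
(ii) Let $S_k\subset W$ be a smooth member of $|kH|$. It has fundamental group $G$ and negative bisectional curvature. By adjunction,
\[
c_1^2(S_k)=k(a+2\kappa k+\delta k^2),\qquad c_2(S_k)=k(b+\kappa k+\delta k^2).
\]
Lemma \ref{lem:dense} with $\lambda=1$ gives density in $[1,3]$. Conversely, every surface of negative bisectional curvature has slope in $(1,3]$, as recalled in Section \ref{sec:prelim}.

(i) Put $S=S_1$. Let $W'\to W$ be the double cover branched along a general member of $|2kH|$, and let $S'\subset W'$ be the preimage of $S$. Both $W'$ and $S'$ are smooth.

The ramification divisor is ample in $W'$ and maps isomorphically onto the branch divisor, which is ample in $W$. The Lefschetz theorem gives $\pi_1(W')\cong\pi_1(W)$. Since $S'$ is ample in $W'$, it also gives $\pi_1(S')\cong G$.

The map $S'\to S$ is finite. By Corollary \ref{cor:finite}, $S'$ has a K\"ahler metric of negative holomorphic sectional curvature. The formulas for a double cover give
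\[
s(S')=\frac{c_1^2(S)+2(\kappa+\delta)k+\delta k^2}{c_2(S)+(\kappa+\delta)k+2\delta k^2}.
\]
The four numbers $c_1^2(S)$, $c_2(S)$, $\kappa+\delta$, $\delta$ again satisfy \eqref{eq:limits}. Lemma \ref{lem:dense} with $\lambda=2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:TU}]
The surfaces in Theorem \ref{thm:group}(ii) are Brody hyperbolic, and their cotangent and canonical bundles are ample. For the last assertion, take $G$ trivial.
\end{proof}

\subsection{Realization of all rational slopes}

The next lemma combines Sommese's base change \cite{Som} with Corollary \ref{cor:finite}.

\begin{lemma}\label{lem:base}
Let $S$ be a compact K\"ahler surface of negative holomorphic sectional curvature, with a nonconstant map to a curve of genus at least $2$. Then every rational number strictly between $s(S)$ and $2$ is the slope of a compact K\"ahler surface of negative holomorphic sectional curvature.
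\end{lemma}

\begin{proof}
By Stein factorization we may assume that the map $S\to C$ has connected fibers. Their genus $g$ is at least $2$, because $S$ is hyperbolic.

Let $e,n\geq1$. Let $C'\to C$ be a connected \'etale cover of degree $e$, followed by a double cover with $2n$ branch points lying over regular values. Then $S'=S\times_CC'$ is smooth, connected and finite over $S$, so Corollary \ref{cor:finite} applies to it. Its Chern numbers are
\[
c_1^2(S')=2e\,c_1^2(S)+4n(2g-2),\qquad c_2(S')=2e\,c_2(S)+2n(2g-2).
\]
As $n/e$ runs through the positive rationals, $s(S')$ takes every rational value strictly between $s(S)$ and $2$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:all}]
By \eqref{eq:Tm}, $s(T_m)\to2/7$. Corollary \ref{cor:nodal} and Lemma \ref{lem:base} give all rational numbers in $(2/7,2)$.

Next take $M$ to be a curve of genus $2$ in the construction above. The surfaces $S_1$ have slopes tending to $3$. The map $S_1\to M$ is an isomorphism on fundamental groups, so it is nonconstant. Lemma \ref{lem:base} gives all rational numbers in $(2,3)$.

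Finally, a product of two hyperbolic curves has slope $2$, and a compact ball quotient has slope $3$.
\end{proof}

\subsection{The lower endpoint}

That surfaces of small slope and large $\chi$ have a genus two pencil goes back to Horikawa, Reid and Xiao. We include the argument in the form needed here.

\begin{proof}[Proof of the second assertion of Theorem \ref{thm:all}]
Let $S$ be a compact K\"ahler surface of negative holomorphic sectional curvature with $s(S)<2/7-\epsilon$. Write $K=K_S$ and $\chi=\chi(\mathcal O_S)$. Since $c_1^2+c_2=12\chi$, we have
\begin{equation}\label{eq:small}
K^2\leq(\tfrac83-\epsilon')\chi
\end{equation}
for some $\epsilon'>0$ depending only on $\epsilon$. It suffices to bound $\chi$. Suppose that $\chi$ is large, and put $n=p_g-1\geq\chi-2$. Then $K^2\leq\frac83n$, and $K^2$ is large by Noether's inequality.

\smallskip
\emph{Step 1. The surface is covered by curves $F$ with $K\cdot F$ bounded by an absolute constant.}
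If the canonical image is a curve, it has degree at least $n$. Then $K^2\geq n\,K\cdot F$ for a general member $F$ of the pencil, and we are done.

Otherwise the canonical image is a surface in $\PP^n$. The canonical map is not birational, since that would give Castelnuovo's inequality $K^2\geq3p_g-7$. So the image has degree $d\leq K^2/2\leq\frac43n$.

Let $V$ be a resolution of the image and $L$ the hyperplane class on $V$. A general curve $C\in|L|$ has $h^0(C,L)\geq n>d/2+1$. By Clifford's theorem $L|_C$ is nonspecial, and so $g(C)\leq d+1-n$. Hence
\[
K_V\cdot L=2g(C)-2-d\leq d-2n\leq-d/2.
\]
Thus $K_V+\frac13L$ is not pseudoeffective.

Run the minimal model program for $K_V+\frac13L$. It contracts $(-1)$-curves, and the image $L'$ of $L$ stays nef with $L'^2\geq d\geq n-1$. It ends either with $\PP^2$ and $\deg L'<9$, which is impossible for large $n$, or with a $\PP^1$-bundle whose fibers have $L'$-degree less than $6$.

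So the canonical image is covered by rational curves of degree at most $5$. Each imposes at most six conditions on hyperplanes. Hence some hyperplane contains $\lfloor n/6\rfloor$ general ones. Their moving preimages $F$ in $S$ satisfy $\lfloor n/6\rfloor\,K\cdot F\leq K^2$. This completes Step 1.

\smallskip
\emph{Step 2. The contradiction.}
Passing to components, we may take the curves $F$ irreducible. They move, so $F^2\geq0$. The Hodge index theorem gives $F^2K^2\leq(K\cdot F)^2$, and so $F^2=0$. They are therefore the fibers of a fibration of bounded genus $g\geq2$, over a curve of some genus $h$.

If $g\geq3$, we use Xiao's slope inequality \cite{Xiao},
\[
K^2-8(g-1)(h-1)\geq\bigl(4-\tfrac4g\bigr)\bigl(\chi-(g-1)(h-1)\bigr)\geq0.
\]
It gives $K^2\geq\frac83\chi-\frac{16}3(g-1)$. This contradicts \eqref{eq:small} for large $\chi$.

If $g=2$, every component of a singular fiber has geometric genus at most $1$. As $S$ is hyperbolic, all fibers are smooth. Then $c_2=4(h-1)$, and the displayed inequality gives $K^2\geq8(h-1)=2c_2$. This contradicts $s(S)<2/7$.

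So $\chi$ is bounded in terms of $\epsilon$, and only finitely many slopes lie below $2/7-\epsilon$. Together with the first assertion and the bound $s\leq3$, this identifies the set of accumulation points as $[2/7,3]$.
\end{proof}

\end{document}
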